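\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{maintheorem}{Theorem}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\cj}[2]{{}^{#1}{#2}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\law}{law}

\begin{document}

\title{Choquet-Deny groups and logarithmic moments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Frisch, Hartman, Tamuz and Vahidi Ferdowsi, a finitely generated group that is not virtually nilpotent carries a symmetric, finite entropy measure with non-trivial Poisson boundary. We show that such a measure can be chosen with a finite $\log^{1+c}$ moment, where $c>0$ is an absolute constant. As part of the proof we show that these groups have growth at least $\exp((\log r)^{1+c})$, which improves the bound of Shalom and Tao.
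\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finitely generated group with a word length $|\cdot|$, and let $\mu$ be a probability measure whose support generates $G$ as a semigroup. The pair $(G,\mu)$ is {\em Liouville} if the only bounded solutions of $f(k)=\sum_g\mu(g)f(kg)$ are the constants, and $G$ is {\em Choquet-Deny} if this holds for all such $\mu$. When the entropy $H(\mu)$ is finite, $(G,\mu)$ is Liouville exactly when $\lim_t H(\mu^{*t})/t=0$~\cite{derriennic,kv}.

Virtually nilpotent groups are Choquet-Deny~\cite{dm}. Frisch, Hartman, Tamuz and Vahidi Ferdowsi~\cite{fhtv} proved that every other finitely generated group has a fully supported, symmetric, finite entropy measure that is not Liouville. Erschler and Kaimanovich~\cite{ek} identified the Poisson boundary for measures of this kind; see~\cite{bf,ff} for more recent developments. The constructions of~\cite{fhtv,ek} do not bound the tail of the measure. Tails matter because a non-Liouville measure with a thin tail forces the group to grow quickly~\cite{erschler,ez}, and Erschler and Zheng~\cite{ez} ask what can be learned in this way about general groups. A finite logarithmic moment is also the usual hypothesis in applications of Kaimanovich's strip criterion~\cite{kaimanovich}.

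Our main result supplies such a moment on every group that is not virtually nilpotent.

\begin{maintheorem}\label{thm:main}
There is an absolute constant $c>0$ such that every finitely generated group $G$ that is not virtually nilpotent has a fully supported, symmetric, finite entropy probability measure $\mu$ for which $(G,\mu)$ is not Liouville and
$$\sum_{g\in G}\mu(g)\big(\log(1+|g|)\big)^{1+c}<\infty.$$
Suppose moreover that each quotient of $G$ is either virtually nilpotent or has growth at least $\exp(r^\beta)$ for some $\beta>0$ and all large $r$. Then one can achieve $\sum_g\mu(g)\exp\big((\log(1+|g|))^{c}\big)<\infty$.
\end{maintheorem}

To the best of our knowledge, even a finite logarithmic moment was not known, including for groups of exponential growth. The closest earlier tool is the quantitative Neumann lemma of Gorokhovsky, Matte Bon and Tamuz~\cite{gmt}. For a set of size $e^n$ it provides a switching element, in the sense of~\cite{fhtv}, of length $e^{O(n)}$. In the construction below this just misses a logarithmic moment. We instead find elements of length about $\exp(n^{1-c})$ that switch up to a small loss of entropy.

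The proof uses the following quantitative form of Gromov's theorem~\cite{gromov}. Throughout, generating sets are finite, symmetric and contain the identity $e$, and $Y^r$ is the ball of radius $r$ for the generating set $Y$.

\begin{maintheorem}\label{thm:growth}
There are absolute constants $C,D_0$ such that if $Y$ generates $G$ and $|Y^N|\le N^D$ for some $D\ge D_0$ and $N\ge\exp(D^C)$, then $G$ is virtually polycyclic.
\end{maintheorem}

Virtually polycyclic groups are virtually nilpotent or have exponential growth~\cite{wolf}. Hence a group that is not virtually nilpotent satisfies $|Y^r|\ge\exp((\log r)^{1+c})$ for all large $r$. The best earlier bound that we know of is $r^{c(\log\log r)^c}$, due to Shalom and Tao~\cite{st}.

\subsection{Stronger moment conditions}
One would like to have $\sum_g\mu(g)|g|^\alpha<\infty$ in Theorem~\ref{thm:main}, for an absolute $\alpha>0$. We do not prove this. By the growth estimates of~\cite{erschler,ez} it would imply Grigorchuk's gap conjecture with some positive exponent, which is open~\cite{grigorchuk}. Conversely, that conjecture would make the extra hypothesis in Theorem~\ref{thm:main} automatic.

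\subsection{Origins of the arguments}
The use of rare, long switching steps is from~\cite{fhtv}. The proof of Theorem~\ref{thm:growth} follows Kleiner~\cite{kleiner} and Shalom and Tao~\cite{st} in building a finite dimensional, approximate representation, although we use no harmonic functions. Shrinking by commutators goes back to proofs of Jordan's theorem and to Gleason, and is central in~\cite{st,bgt}. We also borrow a counting argument of Milnor~\cite{milnor}, the determinant maximization of Kiefer and Wolfowitz~\cite{kw}, Bochert's bound on the support of a commutator, and an entropy argument of Nayak~\cite{nayak}. The conditioning on products in \S\ref{sec:loss} is in the spirit of~\cite{ggmt}.

\section{Proofs}

We write $\cj{g}{w}=gwg^{-1}$, $\cj{F}{w}=\{\cj{g}{w}:g\in F\}$ and $[u,v]=uvu^{-1}v^{-1}$. Centralizers are denoted by $C_G(\cdot)$, Shannon entropy by $H$, and mutual information by $I$. Constants in $O(\cdot)$ are absolute unless a subscript says otherwise, and $\poly(\kappa)$ stands for $\kappa^{O(1)}$.

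Call a finitely generated group {\em N-critical} if it is not virtually nilpotent but all its proper quotients are. Define {\em P-critical} in the same way, with ``polycyclic'' in place of ``nilpotent''. Virtually polycyclic groups are finitely presented. So, by Zorn's lemma, a finitely generated group that is not virtually nilpotent (respectively, polycyclic) has an N-critical (respectively, P-critical) quotient.

An N-critical group $G$ is ICC, that is, its non-trivial conjugacy classes are infinite. Indeed, if a finite class generated $K\ne\{e\}$, then the finite index subgroup $C_G(K)$ would be a central extension of a subgroup of $G/K$, and so virtually nilpotent.

Theorem~\ref{thm:main} follows from the next proposition, which we prove in \S\ref{sec:end}.

\begin{proposition}\label{prop:switch}
There is an absolute constant $C$ with the following property. Let $G$ be N-critical with generating set $S$, let $n$ be an integer that is large in terms of $(G,S)$, and let $\log n\le\kappa\le n^{1/C}$. Let $X,X'$ be i.i.d.\ with values in $A\subseteq S^R$, where $|A|\le e^n$ and $R\ge1$ is an integer. Then there is a $g\in G$ with $|g|\le Re^{n/\kappa}$ and
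$$H(X\mid XgX')\le n/\kappa.$$
If $|S^r|\ge\exp(r^\beta)$ for some $\beta>0$ and all large $r$, then this inequality also holds for some $g$ with $|g|\le R\exp(\kappa^C)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a generating set $S$ and an N-critical quotient $Q$ of $G$. Put $p_0=\lambda_0=1/2$, and for $i\ge1$ put
$$\theta_i=(i+7)^{-2/3},\qquad p_i=\theta_i\lambda_{i-1},\qquad\lambda_i=(1-\theta_i)\lambda_{i-1}.$$
Then $\lambda_i=\sum_{j>i}p_j$ and $\log(1/\lambda_i)\sim3i^{1/3}$. Let $\mu_0$ be uniform on $S$. For elements $g_i$ to be chosen, let
$$\mu_i=\tfrac12(1-\theta_i)(\delta_{g_i}+\delta_{g_i^{-1}})+\theta_i\,\mathrm{Unif}(S^i),\qquad\mu=\sum_{i\ge0}p_i\mu_i.$$
This measure is symmetric and fully supported, and has finite entropy since $H(\mu_i)=O_S(i+1)$.

Sample each step of the walk by first drawing its index $i$. Let $\tau_i$ be the number of steps before the first one of index greater than $i$, and let $X_i$ be the image in $Q$ of their product. With $X=X_{i-1}$ and an independent copy $X'$, put
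$$\ell_i=H(X\mid Xg_iX')=2H(X)-H(Xg_iX').$$
The law of $X$ is symmetric, so $g_i^{-1}$ gives the same value. Now $X_i$ is a product of independent copies of $X$ separated by steps of index $i$, and there are $l$ such steps with probability $\theta_i^l(1-\theta_i)$. Given these steps, the entropy of $X_i$ is at least $H(X)$, and with probability at least $\theta_i(1-\theta_i)^2$ it equals $2H(X)-\ell_i$. So $h_i=\lambda_iH(X_i)$ satisfies
$$h_i\ge(1-\theta_i)\big(1+\theta_i(1-\theta_i)^2\big)h_{i-1}-p_i\ell_i\ge(1-3\theta_i^2)h_{i-1}-p_i\ell_i.$$
Therefore $\inf_ih_i>0$, provided that
\begin{align}\label{eq:budget}
\sum_{i\ge1}p_i\ell_i<h_0\prod_{i\ge1}(1-3\theta_i^2).
\end{align}
The right hand side is positive and does not depend on the $g_i$.

Assume \eqref{eq:budget}. Let $t=\lceil1/\lambda_i\rceil$, and let $Z$ be the image in $Q$ of $t$ steps conditioned to have index at most $i$. The conditioning event has probability at least $1/8$, so $H(\mu^{*t})\ge H(Z)/8$. Also
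$$H(X_i)\le H(\tau_i)+\E\lceil\tau_i/t\rceil\, H(Z)\le O(\log t)+2H(Z).$$
Letting $i\to\infty$ gives $\lim_tH(\mu^{*t})/t>0$, so $(G,\mu)$ is not Liouville.

We choose the $g_i$ recursively in $Q$, and lift them to elements of $G$ of the same length. Let $R_0=1$ and $R_i=\max\{i,|g_1|,\ldots,|g_i|\}$. For large $i$ let $T=1/\lambda_{i-1}$ and $n=\lceil i^3T\rceil$. On the event $\tau_{i-1}\le iT$, the variable $X$ takes at most $e^n$ values, all of length at most $nR_{i-1}$. This event fails for $X$ or $X'$ with probability at most $2e^{-i}$, and given the failure $X$ has entropy $O_S(i^2T)$. Hence for any $i^5\le\kappa\le n^{1/C}$, Proposition~\ref{prop:switch} applied to the conditioned variables gives a $g_i$ with $\ell_i\le n/\kappa+1$. Then $p_i\ell_i=O(i^{-2})$.

This works for all $i\ge i_0$, where $i_0$ does not depend on earlier choices. We take $i_0$ so large that these terms contribute less than half of the bound in \eqref{eq:budget}. For $i<i_0$ we use switching elements as in~\cite{fhtv}. Since $Q$ is ICC and is not a finite union of cosets of infinite index subgroups~\cite{neumann}, for each finite $A\subset Q$ there is a $g$ such that $(x,x')\mapsto xgx'$ is injective on $A\times A$. As $H(X)<\infty$, this makes $\ell_i$ as small as we like. Thus \eqref{eq:budget} holds.

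Taking $\kappa=n^{1/C}$ and $c=1/(2C)$ gives $\log R_i\le\lambda_i^{-(1-c)}$ for large $i$, and so $\sum_ip_i(\log(1+R_i))^{1+c}<\infty$. Under the extra growth hypothesis take $\kappa=i^5$. Then $\log R_i\le i^{5C+2}$ for large $i$, and $\sum_ip_i\exp((\log(1+R_i))^c)<\infty$ for $c=1/(20C+8)$.
\end{proof}

\subsection{Chains of Subgroups}
We will use the following fact twice: a finitely generated group $K$ with $K/Z(K)$ virtually polycyclic is itself virtually polycyclic. It holds because $K/Z(K)$ is finitely presented, so that $Z(K)$ is finitely generated.

\begin{lemma}\label{lem:chain}
Let $G$ be P-critical with generating set $Y$, and let $|Y^N|\le2^d$ for an integer $d$.
\begin{enumerate}
\item A non-trivial normal subgroup $K$ is not virtually polycyclic. If it is finitely generated then $C_G(K)=\{e\}$.
\item If $w_1,\ldots,w_k\in Y^{N/(d+1)}$ and $w_j\notin\langle w_1,\ldots,w_{j-1}\rangle$ for all $j$, then $k\le d$.
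\item If $z\ne e$ and $(d+1)(|z|+2d)\le N$, then there are $x_1,\ldots,x_d\in Y^d$ such that the $\cj{x_i}{z}$ generate a normal subgroup. In particular, no $w\ne e$ commutes with all of them.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The first statement holds because $G/K$ is virtually polycyclic and $G$ is not. If $C_G(K)\ne\{e\}$ then $Z(K)\ne\{e\}$, since otherwise $G$ embeds in $G/K\times G/C_G(K)$. So $K/Z(K)$, and hence $K$, is virtually polycyclic, a contradiction.

(2) The products $w_1^{\epsilon_1}\cdots w_j^{\epsilon_j}$ with $\epsilon\in\{0,1\}^j$ are distinct, which is impossible for $j=d+1$.

(3) Start with $w_1=z$. While $\langle w_1,\ldots,w_j\rangle$ is not normal, let $w_{j+1}$ be an element $\cj{u}{w_i}$ outside it, with $u\in Y$. Now apply (2) and (1).
\end{proof}

We also note that in any group, for all $v,v',\rho,r$,
\begin{align}\label{eq:fiber}
|\{g\in Y^\rho:\cj{g}{v}=v'\}|\cdot|\cj{Y^r}{v}|\le|Y^{\rho+r}|.
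\end{align}
Indeed, if $F$ is the first set, then the sets $Fx^{-1}$ with $x\in Y^r$ are disjoint for distinct values of $\cj{x}{v}$.

\subsection{Approximate Representations}
Here $G$ acts on $\ell^2(G)$ by left translation. For operators, $\norm{\cdot}$ is the operator norm and $\norm{\cdot}_2$ is the Hilbert-Schmidt norm.

\begin{lemma}\label{lem:dim}
Let $D$ be a large integer, $s\ge1$, $\log N\ge1000\log D$ and $|Y^N|\le N^D$. There are a unit vector $\phi\in\ell^2(G)$ supported in $Y^{\sqrt N}$ and a subspace of dimension at most $D^{O(s)}$ that is within $N^{-2s}$ of $g\phi$ for every $g\in Y^{N^{1/4}}$.
\end{lemma}
\begin{proof}
Write $V(r)=|Y^r|$, and let $t_i=D^{2i}\lfloor N^{1/4}\rfloor$ for $0\le i\le\log N/(8\log D)$. Call an interval $[t_i,t_{i+1}]$ good if it contains integers $\rho$ and $r=\rho+t_i$ with $V(r)\le2V(\rho)$. Across any other interval $V$ grows by a factor of at least $2^{D^2-1}$, so there are $j\ge1+\log N/(10\log D)$ good ones. Listing their radii in order and putting $r_0=t_0$, we have
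$$r_{l-1}+\rho_l\le r_l\le\sqrt N,\qquad V(r_l)\le2V(\rho_l)\qquad(1\le l\le j).$$
Let $\xi_l$ be the uniform probability measure on $Y^{\rho_l}$, and let $T_l\colon\ell^2(Y^{r_{l-1}})\to\ell^2(Y^{r_l})$ be $f\mapsto f*\xi_l$. Then $\norm{T_l}_2^2=V(r_{l-1})/V(\rho_l)\le2V(r_{l-1})/V(r_l)$.

The product of the $k$ largest singular values of an operator is the norm of its $k$th exterior power, so it is submultiplicative. For $T_l$ it is at most $(\norm{T_l}_2^2/k)^{k/2}$. Hence the $k$th singular value of $T=T_j\cdots T_2$ is at most $(2/k)^{(j-1)/2}\sqrt{V(r_1)/V(r_j)}$.

Let $\Phi=\xi_1*\cdots*\xi_j$ and $\phi=\Phi/\norm{\Phi}$. We have $\norm{\Phi}\ge V(r_j)^{-1/2}$. For $g\in Y^{r_0}$ we have $g\Phi=T(g\xi_1)$, where $\norm{g\xi_1}^2\le2/V(r_1)$. So $g\phi$ is within $\sqrt2(2/k)^{(j-1)/2}$ of the span of the first $k$ left singular vectors of $T$. Take $k=\lceil2D^{50s}\rceil$.
\end{proof}

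\begin{proposition}\label{prop:rep}
Let $G$ be P-critical, $D$ a large integer, $s\ge1$ and $|Y^N|\le N^D$, where $\log N/(s\log D)$ exceeds a large absolute constant. Put $t=N^{1/100}$. There are an $m\le D^{O(s)}$ and a map $\pi\colon Y^t\to U(m)$ such that:
\begin{enumerate}
\item $\norm{\pi(gh)-\pi(g)\pi(h)}\le1/t$ whenever $g,h,gh\in Y^t$.
\item If $\norm{\pi(y)-1}\le1/10$ for some $y\in Y^{\sqrt t}\setminus\{e\}$, then some non-trivial normal subgroup of $G$ has a generating set $Y_1$ with $Y_1^{N^s}\subseteq Y^N$.
\end{enumerate}
\end{proposition}
\begin{proof}
Take $\phi$ from Lemma~\ref{lem:dim}, let $k$ be the dimension there, and put $\eta=N^{-2s}$ and $d=\lceil D\log_2N\rceil$. By the hypothesis on $N$, the quantities of the form $D^{O(s)}(\log N)^{O(1)}$ below are at most $N^{1/1000}$.

For a probability measure $p$ on $Y^\rho$ let $\Sigma_p=1+\eta^{-2}\sum_gp(g)\Pi_g$, where $\Pi_g$ is the projection onto $g\phi$. Let $\Theta(\rho)=\max_p\log\det\Sigma_p$. For $\rho\le N^{1/4}$ the eigenvalues of $\Sigma_p-1$ are at most $\eta^{-2}$, and by Lemma~\ref{lem:dim} those after the first $k$ sum to at most $1$. So $0\le\Theta(\rho)\le t$, and there is a $\rho\in[N^{1/4}/2,N^{1/4}-t]$ with $\Theta(\rho+t)-\Theta(\rho)\le N^{-1/5}$. Let $\Sigma$ attain $\Theta(\rho)$.

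For $h\in Y^t$ put $\Sigma'=h\Sigma h^{-1}$. Then $(\Sigma+\Sigma')/2$ is a competitor for $\Theta(\rho+t)$. So the eigenvalues $\gamma$ of $\Sigma^{-1/2}\Sigma'\Sigma^{-1/2}$ satisfy
$$\sum_\gamma\log\frac{1+\gamma}{2\sqrt\gamma}\le N^{-1/5}.$$
All terms are non-negative, so each $\gamma$ is $1+O(N^{-1/10})$. Since $\Sigma\ge1$, we get $\norm{h\Sigma^{-1}h^{-1}-\Sigma^{-1}}=O(N^{-1/10})$.

At most $k+1$ eigenvalues of $\Sigma^{-1}$ lie in $(0,1/2]$, so its spectrum has a gap of length $1/(4k+8)$ inside $[1/4,1/2]$. Let $P$ be the spectral projection below the gap, and let $m\le k+1$ be its rank. By the Davis-Kahan inequality~\cite[\S VII.3]{bhatia}, $\norm{hPh^{-1}-P}$ is at most a constant times the size of the perturbation divided by the gap. Thus
\begin{align}\label{eq:P}
\norm{hP-Ph}\le t^{-2}\qquad(h\in Y^t).
\end{align}
Differentiating $\log\det\Sigma_p$ at the maximizer in the direction of $\delta_g$ gives $\eta^{-2}\langle\Sigma^{-1}g\phi,g\phi\rangle\le\operatorname{tr}(1-\Sigma^{-1})\le k+1$. Hence
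\begin{align}\label{eq:close}
\norm{(1-P)g\phi}\le\eta':=2\eta\sqrt{k+1}\qquad(g\in Y^\rho).
\end{align}
Let $\pi(h)$ be the unitary part of $PhP$ on the range of $P$. By \eqref{eq:P} it is within $O(t^{-2})$ of $PhP$, and (1) follows.

For (2), let $z_0=y$. Given $u=z_i$, use Lemma~\ref{lem:chain} to choose $v=\cj{x}{u}$ with $x\in Y^d$ such that $z_{i+1}=u^{-1}v^{-1}uv\ne e$. We will take $O(\log\log N+s)$ steps, so $|u|,|v|\le4^i(\sqrt t+2d)\le t$ throughout. Put
$$\alpha_i=\norm{(z_i-1)P}+2t^{-2},\qquad\beta_i=\max_{|g|\le\rho-it}\norm{(z_i-1)g\phi}.$$
Both $(u-1)P$ and $(v-1)P$ have norm at most $\alpha_i$, and
$$vu(z_{i+1}-1)=(u-1)(v-1)-(v-1)(u-1).$$
Insert $P+(1-P)$ in the middle of each product. Then \eqref{eq:P} and \eqref{eq:close} give
$$\alpha_{i+1}\le2\alpha_i^2+6t^{-2},\qquad\beta_{i+1}\le2\alpha_i\beta_i+8\eta'.$$
Since $\alpha_0\le1/9$, we have $\alpha_i\le1/t$ from step $O(\log\log N)$ on. Since $\beta_i\le2$, after $O(s)$ more steps $\beta_i\le10\eta'\le N^{-s}$. The set $Y_1=\{e\}\cup\cj{Y^d}{z_i^{\pm1}}$ generates a non-trivial normal subgroup by Lemma~\ref{lem:chain}, and each of its elements moves $\phi$ by at most $N^{-s}$. So for $w\in Y_1^{N^s}$ the supports of $\phi$ and $w\phi$ meet, and $w\in Y^{2\sqrt N}\subseteq Y^N$.
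\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
We may take $D$ to be an integer. If $G$ is not virtually polycyclic, pass to a P-critical quotient and apply Proposition~\ref{prop:rep} with $s=2$. The group $U(m)$ is covered by $e^{O(m^2)}$ sets of diameter $1/20$. For large $C$ this is less than $\sqrt t/2\le|Y^{\sqrt t/2}|$. So there are distinct $g,h\in Y^{\sqrt t/2}$ with $\norm{\pi(g)-\pi(h)}\le1/20$, and (2) applies to $y=h^{-1}g$.

We obtain $Y_1$ with $|Y_1^{N^2}|\le|Y^N|$, and $\langle Y_1\rangle$ is not virtually polycyclic by Lemma~\ref{lem:chain}. It satisfies the hypothesis with the same $D$ and with $N^2$ in place of $N$. Iterating, we find for every $i$ an infinite group with a ball of radius $N^{2^i}$ and size at most $N^D$. This is absurd.
\end{proof}

\subsection{Conjugacy Classes in Groups of Slow Growth}

\begin{proposition}\label{prop:class}
There is an absolute constant $C$ such that the following holds for all large $\kappa$. If $G$ is P-critical, $\log N\ge\kappa^C$ and $|Y^N|\le\exp(e^\kappa)$, then $|\cj{Y^N}{y}|>N^\kappa$ for every $y\in Y\setminus\{e\}$.
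\end{proposition}

The proof occupies this subsection. Suppose that $y\in Y\setminus\{e\}$ has $|\cj{Y^N}{y}|\le N^\kappa$. Put $M=\log N$, $d=\lceil2e^\kappa\rceil$ and $B=\lceil e^{\sqrt M}\rceil$, so that $|Y^N|\le2^d$. No implied constant will depend on $C$. So we may assume that $B$ is much larger than each quantity $\exp(\poly(\kappa))$ below, and much smaller than each $N^{1/\poly(\kappa)}$.

Apply Proposition~\ref{prop:rep} with $D=d$ and $s=\kappa+1$, so that $\log m=O(\kappa^2)$. We claim that
\begin{align}\label{eq:discrete}
\norm{\pi(w)-1}>1/10\qquad\text{for all }w\in Y^{\sqrt t}\setminus\{e\}.
\end{align}
Otherwise take $Y_1$ from that proposition. The increasing sets $\cj{Y_1^l}{y}$, $l\le N^{\kappa+1}$, have size at most $N^\kappa$, so two consecutive ones coincide. Then $y$ centralizes a finite index subgroup of $\langle Y_1\rangle$, which we can take to be characteristic. This subgroup is finitely generated, infinite and normal in $G$, contradicting Lemma~\ref{lem:chain}.

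Let $r(\ell)$ be the minimum of $\norm{\pi(w)-1}_2^2$ over $0<|w|\le\ell$. For $1\le\ell\le\sqrt t$ it lies in $[1/100,4m]$, by \eqref{eq:discrete}. So there is an $\ell\in[t^{1/4},\sqrt t/100]$ with $r(100\ell)\ge r(\ell)/2$. Let $b$ attain $r(\ell)$, and define
$$\supp w=\{g\in G:[w,\cj{g}{b}]\ne e\}.$$
This is the union of the cosets in $G/C_G(b)$ that $w$ moves. As for any permutations, $\supp\cj{h}{w}=h\supp w$, $\supp uv\subseteq\supp u\cup\supp v$, and
\begin{align}\label{eq:bochert}
\supp[u,v]\subseteq J\cup uJ\cup vJ,\qquad\text{where }J=\supp u\cap\supp v.
\end{align}

For each $1\le r\le t$ there is a $\rho\le B^2r$ with $|Y^{\rho+r}|\le(1+1/B)|Y^\rho|$. Under the uniform measure on $Y^\rho$, translating a set on either side by an element of $Y^r$ changes its measure by at most $1/B$. Let $\lambda$ be such a measure for $r=t^{1/5}$, and $\nu$ one for $r=B$. They live on $Y^\ell$ and $Y^{B^3}$, respectively.

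By Lemma~\ref{lem:chain}(3) for $b$, if $w\ne e$ then $d$ right translates of $\supp w$ by elements of $Y^d$ cover $G$. So $\lambda(\supp w)\ge1/(2d)$. Let $q(\ell')$ be the minimum of $\lambda(\supp w)$ over $0<|w|\le\ell'$. By the pigeonhole principle there are $B^3\le\ell_1<\ell_2\le t^{1/6}$ with
$$\log(\ell_2/\ell_1)\ge M/O(\kappa),\qquad q(\ell_1)\le2q,\quad\text{where }q:=q(\ell_2).$$
Call $w$ {\em short} if $|w|\le\ell_2/4$. A {\em chain} is a sequence $w_1,\ldots,w_k$ of short elements such that, for each $j$, some short $u_j$ commutes with $w_1,\ldots,w_{j-1}$ but not with $w_j$.

\begin{claim}\label{claim:chain}
Every chain satisfies $k\le O(\kappa^2)\,\lambda\big(\bigcup_j\supp w_j\big)/q$.
\end{claim}
\begin{proof}
By Lemma~\ref{lem:chain}, $k\le d$. Put $f(g)=(\pi(\cj{g}{b})-1)/\sqrt{r(\ell)}$, an element of the space $\mathcal M$ of $m\times m$ matrices with the norm $\norm{\cdot}_2$. Let $g,g',h\in Y^{2\ell}$. Up to errors $O(\sqrt m/t)$ we have $\norm{f(g)}_2=1$ and $\pi(h)f(g)\pi(h)^{-1}=f(hg)$. By the choice of $\ell$, $\norm{f(g)-f(g')}_2^2\ge1/3$ whenever $\cj{g}{b}\ne\cj{g'}{b}$.

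Let $U=\bigcup_j\supp w_j$ and $\Lambda=\lambda(U)$. For $w=w_j^{\epsilon_j}\cdots w_1^{\epsilon_1}$ with $\epsilon\in\{0,1\}^j$, let
$$\psi_w=\big(\sqrt\Lambda,\ g\mapsto1_U(g)f(wg)\big)\in\mathbb C\oplus L^2(\lambda;\mathcal M).$$
Let $V_j$ be the unitary that fixes the first summand and conjugates values in the second by $\pi(w_j)$. Then $V_j^{\epsilon_j}\cdots V_1^{\epsilon_1}\psi_e=\psi_w+O(1/B)$. Let $\varrho_j$ be the average over $\epsilon$ of the rank one projections onto the vectors $V_j^{\epsilon_j}\cdots V_1^{\epsilon_1}\psi_e$. The second component of each such vector is $1_Uf$ followed by a linear map of $\mathcal M$. So the von Neumann entropy $\mathsf S$ satisfies $\mathsf S(\varrho_k)\le\log(m^4+1)=O(\kappa^2)$. It remains to show that each step adds at least a constant times $q/\Lambda$.

Fix $j$ and let $u=u_j$. Define $L_1(\alpha,v)=v-\alpha\Lambda^{-1/2}1_Uf$. Then $\norm{L_1}\le2$, and $L_1\psi_w(g)=f(wg)-f(g)$, since both sides vanish off $U$. Define a contraction of $L^2(\lambda;\mathcal M)$ by $Tv(g)=\pi(u)v(u^{-1}g)\pi(u)^{-1}$, where $v$ is extended by zero. Then $L=(T-1)L_1$ has norm at most $4$, and $L\psi_w$ is within $O(B^{-1/2})$ of the function
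$$g\mapsto f(uwu^{-1}g)-f(wg).$$
If $\epsilon_j=0$ this function is zero. If $w=w_jw'$, its values have squared norm at least $1/3$ when $w'g\in\supp(w_j^{-1}uw_ju^{-1})$, and these $g$ have measure at least $q-1/B$.

Since $\norm{\psi_e}^2$ is close to $2\Lambda$, the test $0\le L^*L/16\le1$ succeeds with probability $O(1/(B\Lambda))$ in the state $\varrho_{j-1}$, and with probability at least $q/(200\Lambda)$ in the state $V_j\varrho_{j-1}V_j^*$. Choose one of these two states by a fair coin. As $1/B$ is much smaller than $q$, the mutual information between the coin and the outcome is at least a constant times $q/\Lambda$. By Holevo's bound~\cite{holevo}, it is at most the entropy of the average state minus the average of the entropies. This difference is $\mathsf S(\varrho_j)-\mathsf S(\varrho_{j-1})$.
\end{proof}

\begin{claim}\label{claim:dense}
There are a $z\ne e$ with $|z|\le2\sqrt{\ell_1\ell_2}$ and $|\cj{Y^{N/4}}{z}|\le N^{4\kappa}$, and a set $F\subseteq Y^{B^3}$ with $\nu(F)\ge\exp(-\poly(\kappa))$, such that every chain in $\cj{F}{z}$ has length $O(\kappa^4)$.
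\end{claim}
\begin{proof}
Let $a_0$ attain $q(\ell_1)$, and choose $x\in Y^d$ with $a=[y,\cj{x}{a_0}]\ne e$. Then $a$ is a product of two conjugates of $a_0^{\pm1}$, and also of two conjugates of $y^{\pm1}$. So
$$|a|\le3\ell_1,\qquad\lambda(\supp a)\le5q,\qquad|\cj{Y^{N/2}}{a}|\le N^{2\kappa}.$$
The interval $[3\ell_1,\sqrt{\ell_1\ell_2}]$ contains $M/O(\kappa^2)$ disjoint intervals $[R,12dR]$. For one of them, $\mathcal O=\cj{Y^{12dR}}{a}$ satisfies $|\mathcal O|\le\exp(O(\kappa^3))|\cj{Y^R}{a}|$. Choose $\rho\in[R,3dR]$ with $|Y^{\rho+R}|\le2|Y^{\rho-R}|$, and let
$$\mathcal G=\{g\in Y^\rho:[a,\cj{g}{a}]\ne e\}.$$
This set is symmetric, and $|\mathcal G|\ge|Y^{\rho-R}|/d$ by Lemma~\ref{lem:chain}(3). So by \eqref{eq:fiber}, for $g$ uniform in $\mathcal G$, every atom of the law of $\cj{g}{a}$ has mass at most $Q/|\mathcal O|$, where $Q=\exp(\poly(\kappa))$.

Let $J_g=\supp a\cap g\supp a$, and let $p=O(\kappa^2)$ be an integer to be chosen. For $g_1,\ldots,g_p$ independent and uniform in $\mathcal G$, put $\varepsilon(g)=\E\,\lambda(J_g\setminus\bigcup_iJ_{g_i})$. Among $p+1$ subsets of $\supp a$, the parts covered by only one of them are disjoint. So by exchangeability the mean of $\varepsilon$ on $\mathcal G$ is at most $5q/p$. Fix $g\in\mathcal G$ with $\varepsilon(g)+\varepsilon(g^{-1})\le10q/p$, and let $z=[a,\cj{g}{a}]$. It satisfies the two stated bounds.

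For $h\in Y^{B^3}$, \eqref{eq:bochert} gives
$$\supp\cj{h}{z}\subseteq hJ_g\cup haJ_g\cup hgaJ_{g^{-1}}.$$
For each of $x=h,ha,hga$ take $p$ random elements $\cj{xg_i}{a}\in\mathcal O$, all $3p$ independent. Their supports cover $\supp\cj{h}{z}$ up to expected measure $20q/p+3/B\le21q/p$. So with probability at least $1/2$ they cover it up to measure $42q/p$. Hence a uniform tuple in $\mathcal O^{3p}$ does so with probability at least $Q^{-3p}/2$. Averaging over $h$, some fixed tuple does so for all $h$ in a set $F$ with $\nu(F)\ge Q^{-3p}/2$.

Each element of $\mathcal O$ has support of measure at most $6q$. By Claim~\ref{claim:chain}, a chain of length $k$ in $\cj{F}{z}$ has $k\le O(\kappa^2)(18p+42k/p)$. Taking $p$ to be a large constant times $\kappa^2$ gives $k=O(\kappa^4)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:class}]
We will find a non-trivial virtually polycyclic subgroup with finitely many conjugates. Let $\zeta$ be the law of $\cj{h}{z}$ for $h\sim\nu$, and let $k=O(\kappa^4)$ bound the lengths of chains in $\cj{F}{z}$. Start with $Z=\cj{F}{z}$. While some short $u\notin C_G(Z)$ commutes with more than half of the $\zeta$-mass of $Z$, replace $Z$ by $Z\cap C_G(u)$. One discarded element from each step, listed in reverse order, forms a chain. So the process stops within $k$ steps, with $\zeta(Z)\ge\exp(-\poly(\kappa))$.

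Draw $z_1,\ldots,z_k$ independently from $\zeta$ conditioned on $Z$. If a short $u\notin C_G(Z)$ commutes with $z_1,\ldots,z_{j-1}$, then with probability at least $1/2$ it does not commute with $z_j$. There is no chain of length $k+1$ in $Z$. So with probability at least $2^{-k}$ the tuple is a {\em base}: every short element that centralizes it centralizes $Z$.

Let $\sigma=\lfloor\ell_2/8\rfloor$, and for $x\in Y^B$ let $c(x)=C_G(xZx^{-1})\cap Y^\sigma$. If a base is conjugated by $x$, its centralizer meets $Y^\sigma$ in exactly $c(x)$. By the near invariance of $\nu$, the $k$-tuples with this last property have $\zeta^{\times k}$-measure at least $(\zeta(Z)/2)^k-k/B$. These sets of tuples are disjoint for different values of $c(x)$, so there are at most $\exp(\poly(\kappa))$ values. For each value $c$ and each $0\le j\le B$ let
$$K_j(c)=\big\langle xZx^{-1}:\ x\in Y^j,\ c(x)\cap Y^{\sigma-2j}=c\cap Y^{\sigma-2j}\big\rangle.$$
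These groups increase with $j$, and by Lemma~\ref{lem:chain}(2) each increases strictly at most $d$ times. So there is a $j<B$ with $K_{j+1}(c)=K_j(c)$ for all $c$.

If $c(x)$ and $c(x')$ agree in $Y^{\sigma-2j}$ and $u\in Y$, then $c(ux)$ and $c(ux')$ agree in $Y^{\sigma-2j-2}$. So conjugation by $u$ maps each $K_j(c)$ into some $K_{j+1}(c')=K_j(c')$. The same holds for $u^{-1}$, and so conjugation permutes the maximal members of this finite family. Let $K=K_j(c)$ be one of them. It is non-trivial and has finitely many conjugates.

The defining generators of $K$ give a generating set $Y_K\subseteq Y^{3\sqrt{\ell_1\ell_2}}$. Put $N'=\sigma/(12\sqrt{\ell_1\ell_2})$, so that $\log N'\ge M/O(\kappa)$. Fix a base, conjugated by one of the $x$ that define $K$. If $w,w'\in Y_K^{N'}$ conjugate this tuple in the same way, then $w^{-1}w'\in c\cap Y^{\sigma-2j}$, and so $w^{-1}w'\in Z(K)$. Thus the image of $Y_K^{N'}$ in $K/Z(K)$ has size at most $N^{4\kappa k}\le(N')^{\poly(\kappa)}$. By Theorem~\ref{thm:growth}, $K/Z(K)$ is virtually polycyclic, and hence so is $K$.

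Let $G_1$ be a finite index normal subgroup of $G$ that normalizes $K$. The finitely many conjugates of $K\cap G_1$ are normal in $G_1$, so their product is a virtually polycyclic normal subgroup of $G$. By Lemma~\ref{lem:chain} it is trivial. Then $[K,G_1]\subseteq K\cap G_1=\{e\}$, and so $K\subseteq C_G(G_1)=\{e\}$, a contradiction.
\end{proof}

\subsection{From Entropy Loss to an Almost Invariant Measure}\label{sec:loss}
Let $G,S,n,\kappa,X,X',A,R$ be as in Proposition~\ref{prop:switch}, and let $Y=S^{2R}$. Say that there is {\em loss up to radius $r$} if $H(X\mid XgX')\ge n/\kappa$ for all $g\in Y^r$.

\begin{proposition}\label{prop:absorb}
There is an absolute constant $C_1$ such that the following holds when $\kappa^{C_1}\le n/2$. Suppose that $N\ge1$ and that there is loss up to radius $N\exp(\kappa^{C_1})$. Then there are an integer $E$ with $n^2\le E\le\exp(\kappa^{C_1})$, an element $y\ne e$, and a probability measure $\omega$ with at most $e^E$ atoms, such that
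$$\norm{y\omega-\omega}_1\le1/n\qquad\text{and}\qquad\norm{h\omega h^{-1}-\omega}_1\le E^{-7},$$
the latter for all $h\in S$ and for at least half of the $h\in Y^N$.
\end{proposition}

We need two lemmas. The first replaces $gX'$ by a variable whose law is almost invariant under conjugation.

\begin{lemma}\label{lem:noise}
Let $\sigma$ be a probability measure on $Y^\rho$ with $\sigma(e)\ge1/2$. Let $\Delta\le e^{n/2}$ be a positive integer, $\Lambda=\lceil2\kappa\rceil$ and $T=\Lambda\Delta$. If there is loss up to radius $T\rho$, then there is a random $U\in Y^{2T\rho+1}$, independent of $X$ and taking $e^{O(\kappa n)}$ values, with
$$H(X\mid XU)\ge\frac{n}{3\kappa},\qquad\sum_h\sigma(h)\norm{\law(\cj{h}{U})-\law(U)}_1=O\big(\sqrt{\kappa n/\Delta}\big).$$
\end{lemma}
\begin{proof}
Let $h_1,\ldots,h_T$ be i.i.d.\ with law $\sigma$ and independent of $X,X'$, and let $g_s=h_s\cdots h_1$. For $0\le l\le\Lambda$, let $\Gamma_l$ be the random graph on $A$ that joins $x$ and $\tilde x$ if $\cj{g_s}{(x\tilde x^{-1})}\in A^{-1}A$ for some $s\in[l\Delta,T]$. These graphs decrease with $l$. Let $B_l$ be the ball of radius $\Lambda-l$ around $X'$ in $\Gamma_l$. Since $1\le|B_l|\le e^n$, there is an $l<\Lambda$ with
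$$\E\log|B_l|-\E\log|B_{l+1}|\le n/(2\kappa).$$
Choose $\hat X$ uniformly in $B_{l+1}$, and for $l\Delta\le s\le(l+1)\Delta$ put $U_s=\cj{g_s}{(X'\hat X^{-1})}$. This variable is independent of $X$.

Let $\mathcal F=(h_1,\ldots,h_T,Xg_sX')$. Given $\mathcal F$, any two possible values of $X'$ are adjacent in $\Gamma_l$, so all possible values of $\hat X$ lie in $B_l$. Thus $H(\hat X\mid\mathcal F)\le\E\log|B_l|$, while $H(\hat X\mid\mathcal F,X)=\E\log|B_{l+1}|$. As $XU_s$ is a function of $(\mathcal F,\hat X)$,
$$H(X\mid XU_s)\ge H(X\mid\mathcal F)-I(X;\hat X\mid\mathcal F)\ge n/(2\kappa).$$

The element $U_s$ lies in $\mathcal P_s=g_sAA^{-1}g_s^{-1}$, which is determined by $h_1,\ldots,h_s$. Following a path from $X'$ to $\hat X$ in $\Gamma_{l+1}$ shows that it also lies in the set $\mathcal Q_s$ of products of $\Lambda$ elements of the form $\cj{g_sg_{s'}^{-1}}{v}$, with $s\le s'\le T$ and $v\in A^{-1}A$. This set is determined by $h_{s+1},\ldots,h_T$. The two sets are therefore independent, and both have size at most $e^b$, where $b=3\Lambda n$. So
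$$H(U_s)\le H(U_s\mid\mathcal P_s)+H(U_s\mid\mathcal Q_s)\le2b.$$
Moreover, the set $\Omega_s=\{v:\mathbb P[v\in\mathcal P_s]\ge e^{-2b}\}$ has size at most $e^{3b}$, and a union bound over $\mathcal Q_s$ gives $\mathbb P[U_s\notin\Omega_s]\le e^{-b}$.

For $l\Delta\le s<(l+1)\Delta$ let $\alpha_s=I(h_{s+1};U_s)$ and $\alpha'_s=I(h_{s+1};U_{s+1})$. We have $\alpha_s\le I(h_{s+1};X'\hat X^{-1}\mid h_1,\ldots,h_s)$, so $\sum_s\alpha_s\le2n$. Since $U_{s+1}=\cj{h_{s+1}}{U_s}$, we have $\alpha'_s-\alpha_s=H(U_{s+1})-H(U_s)$. Hence $\alpha_s+\alpha'_s=O(\kappa n/\Delta)$ for some $s$. Pinsker's inequality, applied to both terms, gives
$$\sum_h\sigma(h)\norm{h\law(U_s)h^{-1}-\law(U_{s+1})}_1=O\big(\sqrt{\kappa n/\Delta}\big).$$
The term $h=e$ allows us to replace $\law(U_{s+1})$ by $\law(U_s)$. Finally, let $U=U_s$ if $U_s\in\Omega_s$, and $U=e$ otherwise. This changes the law by at most $2e^{-b}$, and lowers the conditional entropy of $X$ by at most $\log2+ne^{-b}$.
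\end{proof}

For the second lemma, let $V$ be a finitely supported random variable, and let $O_1,O_2,\ldots$ be conditionally independent outputs of a channel with input $V$. Put
$$f(k)=I(V;O_1,\ldots,O_k),\qquad c_k=f(k+1)-f(k),\qquad\Psi=\sum_{l=1}^{2K}\frac{f(l)}{l},$$
where $K=n^6$. The $c_k$ decrease and sum to at most $H(V)$. A {\em degraded} channel is obtained by passing the output through a further channel. Define $f^+\le f$ and $\Psi^+\le\Psi$ for it in the same way. Let $c_k^+=I(V;O^+\mid O_1,\ldots,O_k)$, where $O^+$ is a fresh output of the degraded channel.

\begin{lemma}\label{lem:channel}
For $0<\theta<1$ we have $\sum_{k<K}(c_k-c_k^+)\le\theta H(V)+\frac2\theta(\Psi-\Psi^+)$.
\end{lemma}
\begin{proof}
Let $k'=1+\lfloor\theta k\rfloor$. Comparing with $k$ original and $k'$ degraded outputs gives $f^+(k+k')\le f(k)+k'c_k^+$. Also $f(k+k')\ge f(k)+k'c_{k+k'-1}$. So
$$c_k-c_k^+\le(c_k-c_{k+\lfloor\theta k\rfloor})+\frac{f(k+k')-f^+(k+k')}{k'}.$$
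Sum over $k$. In the first terms, $c_i-c_{i+1}$ is counted at most $\theta i$ times, so they contribute at most $\theta\sum_ic_i\le\theta H(V)$. For the second terms, note that the numbers $l=k+k'$ are distinct and at most $2K$, and that $1/k'\le2/(\theta l)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:absorb}]
Put $J=\lceil\kappa^8\rceil$, $L=2^{J(J+2)}$, $E=Ln^2$ and $\Delta=E^{20}$. Construct $U_1,\ldots,U_J$ successively by Lemma~\ref{lem:noise}. For $U_j$, let $\sigma$ give mass $1/2$ to $e$, and divide the rest equally among the point masses of $S$, the uniform measure on $Y^N$, and the laws of $U_1,\ldots,U_{j-1}$. Each part has weight at least $1/n$. All radii involved are at most $N(3T)^J=N\exp(\poly(\kappa))$, and this determines $C_1$.

If $W$ is a product of at most $L$ independent copies of variables $U_i$ with $i>j$, then $W$ takes at most $e^E$ values, and
\begin{align}\label{eq:central}
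\E_h\norm{h\law(W)h^{-1}-\law(W)}_1\le Ln\cdot O\big(\sqrt{\kappa n/\Delta}\big)\le E^{-8}.
\end{align}
Here $h$ may be a fixed element of $S$, or uniform in $Y^N$, or distributed as $U_j$.

We now choose $W$ and $j$. Below, $W_1,W_2,W_3$ are independent copies of $W$. Let $\Psi_X(W)$ be the quantity $\Psi$ for the input $X$ and the channel $x\mapsto xW_1$. Let $\Psi_j(W)$ be the one for the input $U_j$ and the channel $u\mapsto W_1uW_2$. Both are $O(\kappa^2n)$. Start with $W=e$ and $j=J$, and repeat the following two steps.
\begin{enumerate}
\item Replace $W$ by $W_1W_2$ for as long as this lowers $\Psi_j$ by more than $n\kappa^{-5}$.
\item If replacing $W$ by $W_1W_2U_jW_3$ would lower $\Psi_X$ by more than $n\kappa^{-5}$, do so and decrease $j$ by one. Otherwise stop.
\end{enumerate}
Each replacement degrades the channel for $X$, so $\Psi_X$ never increases. There are thus fewer than $J$ replacements of type (2), and fewer than $J$ of type (1) for each $j$. So we stop with $j\ge1$ and with a $W$ that satisfies \eqref{eq:central}. Write $U=U_j$. The two rejected replacements define degraded channels for $U$ and for $X$. Lemma~\ref{lem:channel} with $\theta=\kappa^{-3}$ gives
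\begin{align}\label{eq:damage}
\sum_{k<K}\big(c_k(X)-c_k^+(X)+c_k(U)-c_k^+(U)\big)=O(n/\kappa^2).
\end{align}

Let $\mathcal F_k$ consist of $k$ outputs for $X$ and $k$ outputs for $U$, and let $a_k=H(X\mid XU,\mathcal F_k)$. Let $O=XW_1$ and $O'=W_2UW_3$ be the next outputs. Write $I_k$ for mutual information conditioned on $\mathcal F_k$. Given $\mathcal F_k$, the pairs $(X,O)$ and $(U,O')$ are independent, so
\begin{align*}
a_k-a_{k+1}&=I_k(X,U;O,O'\mid XU)\\
&=c_k(X)+c_k(U)-I_k(XU;O,O')\\
&\le c_k(X)+c_k(U)-I_k(X,U;OO')+I_k(X,U;OO'\mid XU).
\end{align*}
Now $OO'=X\cdot W_1W_2UW_3$. Forgetting the earlier outputs for $U$, which are independent of $X$ and its outputs, gives $I_k(X;OO')\ge c_k^+(X)$. Multiplying on the right by another copy of $W$ gives $I_k(U;OO'\mid X)\ge c_k^+(U)$. So $I_k(X,U;OO')\ge c_k^+(X)+c_k^+(U)$.

Next, $OO'=XU\cdot VW_3$ with $V=U^{-1}W_1W_2U$, so the last term is at most $I(U;V)$. By \eqref{eq:central}, $V$ can be coupled with a variable independent of $U$ so that they differ with probability $\varepsilon\le E^{-8}$. Hence $I(U;V)\le H(\varepsilon,1-\varepsilon)+\varepsilon\,O(\kappa n)\le1/K$. Summing over $k$ and using \eqref{eq:damage},
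$$a_K\ge n/(3\kappa)-O(n/\kappa^2)-1\ge n/(4\kappa).$$

So $X$ has entropy at least $n/(4\kappa)$ given its first $K$ outputs. Let $\tilde X$ be a conditionally independent copy of $X$ given these outputs. By Fano's inequality, $\mathbb P[X\ne\tilde X]\ge1/(5\kappa)$. Let $\omega=\law(W)$. Since $c_K(X)\le n/K$, Pinsker's inequality gives $\E\norm{X\omega-\tilde X\omega}_1\le2\sqrt{2n/K}$. Hence there are $x\ne\tilde x$ with $\norm{x\omega-\tilde x\omega}_1\le1/n$, and we take $y=\tilde x^{-1}x$. The statement about conjugation follows from \eqref{eq:central} and Markov's inequality.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:switch}}\label{sec:end}
Suppose that there is loss up to radius $N\exp(\kappa^{C_1})$, and take $E,y,\omega$ from Proposition~\ref{prop:absorb}. The function $\norm{w}_\omega=\norm{w\omega-\omega}_1$ is symmetric and subadditive, and
\begin{align}\label{eq:small}
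\norm{\cj{g}{y}}_\omega\le2/n\qquad(g\in S^{E^2}).
\end{align}

\begin{claim}\label{claim:partition}
Let $\mathcal P$ be a partition of $G$ that refines $\mathcal P'$, and let $\norm{w}_\omega\le1/10$. Suppose that with probability at least $9/10$ over $v\sim\omega$, the points $v$ and $wv$ share a cell of $\mathcal P'$ but not of $\mathcal P$. Then $H_\omega(\mathcal P\mid\mathcal P')\ge2/5$.
\end{claim}
\begin{proof}
In each cell of $\mathcal P'$ choose a heaviest cell of $\mathcal P$, and let $\Omega$ be their union. On the given event, $v$ and $wv$ are not both in $\Omega$. So $2\omega(\Omega)-1/10\le11/10$. Since $-\log x\ge1-x$, the conditional entropy is at least $1-\omega(\Omega)\ge2/5$.
\end{proof}

As $H(\omega)\le E$, a nested sequence of partitions has at most $5E/2$ steps to which this claim applies.

\begin{claim}\label{claim:polycyclic}
The group $G$ is not virtually polycyclic.
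\end{claim}
We first finish the proof using this claim, which shows that $G$ is P-critical. Start with $w_1=y$, and add conjugates by elements of $S$ as in the proof of Lemma~\ref{lem:chain}(3). By \eqref{eq:small}, Claim~\ref{claim:partition} applies to the partitions into cosets $\langle w_1,\ldots,w_j\rangle v$. So we reach a normal subgroup $\langle w_1,\ldots,w_k\rangle$ with $k\le3E$. Its centralizer is trivial, so every $h\in G$ is determined by $(\cj{h}{w_i})_{i\le k}$.

For at least half of the $h\in Y^N$ we have $\norm{\cj{h}{w_i}}_\omega<2$ for all $i$. Each $\cj{h}{w_i}$ is then a ratio of two atoms of $\omega$. Therefore
\begin{align}\label{eq:slow}
|Y^N|\le2\exp(6E^2)\le2^d,\qquad\text{where }d=\lceil\exp(3\kappa^{C_1})\rceil.
\end{align}
If $|S^r|\ge\exp(r^\beta)$ for large $r$, then \eqref{eq:slow} fails for $N=\exp(\kappa^{C_1+1})$ and large $n$. This proves the second statement of the proposition.

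For the first statement take $N=\frac12\exp(n/\kappa-\kappa^{C_1})$ and $N'=\lfloor N/(d+1)\rfloor$. For large $C$ we have $\log N'\ge n/(2\kappa)$. By \eqref{eq:slow} there is a $\rho\le dN'$ with $|Y^{\rho+N'}|\le2|Y^\rho|$. For each $g\in Y^\rho$ the map $(x,x')\mapsto xgx'$ is not injective on $A\times A$, so $g$ conjugates some $v\in AA^{-1}\setminus\{e\}$ to some $v'\in A^{-1}A$. One pair $(v,v')$ serves at least $e^{-4n}|Y^\rho|$ elements $g$. For this $v\in Y$, \eqref{eq:fiber} gives
$$|\cj{Y^{N'}}{v}|\le2e^{4n}\le(N')^{10\kappa}.$$
For large $C$ this and \eqref{eq:slow} contradict Proposition~\ref{prop:class}, applied with radius $N'$ and parameter $4\kappa^{C_1}$. This proves Proposition~\ref{prop:switch}.

\begin{proof}[Proof of Claim~\ref{claim:polycyclic}]
Suppose that $G$ is virtually polycyclic. Being infinite, it has a non-trivial free abelian normal subgroup $\Lambda$. Take one of minimal rank, so that $G$ acts irreducibly on $\Lambda\otimes\mathbb Q$.

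Some $u\in G$ has an eigenvalue $\tau$ on $\Lambda\otimes\mathbb C$ with $|\tau|>1$. Otherwise all eigenvalues are roots of unity by Kronecker's theorem, and so the kernel of the action on $\Lambda/3\Lambda$ acts unipotently. By Kolchin's theorem this finite index subgroup fixes a non-trivial element of $\Lambda$, which is impossible in an ICC group. Passing to a power, assume $|\tau|\ge10^4$. Let $\chi\colon\Lambda\to\mathbb C$ be a non-zero homomorphism with $\chi(\cj{u}{a})=\tau\chi(a)$.

Let $G_1\supseteq\Lambda$ be a finite index normal subgroup with $G_1/\Lambda$ nilpotent, and fix generators of $G_1$. Since $G$ is ICC, every non-trivial element fails to commute with one of them. So $O_G(1)$ successive commutators with these generators take $y$ into $\Lambda\setminus\{e\}$. By irreducibility, conjugating by an element of length at most the rank of $\Lambda$ then gives an $a\in\Lambda$ with $\chi(a)\ne0$. This $a$ is a product of $O_G(1)$ conjugates of $y^{\pm1}$ by elements of length $O_{G,S}(1)$. By \eqref{eq:small}, for large $n$ the elements $w_j=\cj{u^j}{a}$, $1\le j\le4E$, satisfy $\norm{w_j}_\omega\le1/10$.

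Using coset representatives, extend $\chi$ to $G$ so that $\chi(w_jv)=\chi(v)+\tau^j\chi(a)$ for all $v$. Take nested dyadic square grids in $\mathbb C$, the $j$th with side between $100|\tau^j\chi(a)|$ and $200|\tau^j\chi(a)|$, for $0\le j\le4E$. Translate them all by a uniform point of a largest square, and let $\mathcal P_j$ be their preimages under $\chi$. The points $v$ and $w_jv$ never share a cell of $\mathcal P_{j-1}$, and they share a cell of $\mathcal P_j$ with probability at least $49/50$. So for some translation, Claim~\ref{claim:partition} applies to at least four fifths of the $4E$ steps. This is more than $5E/2$, a contradiction.
\end{proof}

\begin{thebibliography}{99}
\bibitem{bf} T.~B\'enard and J.~Frisch, \emph{Classification of Choquet-Deny Lie groups}, arXiv:2609.11731.
\bibitem{bhatia} R.~Bhatia, \emph{Matrix analysis}, Springer, 1997.
\bibitem{bgt} E.~Breuillard, B.~Green and T.~Tao, \emph{The structure of approximate groups}, Publ. Math. IH\'ES 116 (2012).
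\bibitem{derriennic} Y.~Derriennic, \emph{Quelques applications du th\'eor\`eme ergodique sous-additif}, Ast\'erisque 74 (1980).
\bibitem{dm} E.~B.~Dynkin and M.~B.~Maljutov, \emph{Random walk on groups with a finite number of generators}, Dokl. Akad. Nauk SSSR 137 (1961).
\bibitem{erschler} A.~Erschler, \emph{Boundary behavior for groups of subexponential growth}, Ann. of Math. 160 (2004).
\bibitem{ek} A.~Erschler and V.~A.~Kaimanovich, \emph{Arboreal structures on groups and the associated boundaries}, arXiv:1903.02095.
\bibitem{ez} A.~Erschler and T.~Zheng, \emph{Growth of periodic Grigorchuk groups}, Invent. Math. 219 (2020).
\bibitem{ff} B.~Forghani and J.~Frisch, \emph{Non-stability of Liouville measures under convex combinations}, arXiv:2602.01318.
\bibitem{fhtv} J.~Frisch, Y.~Hartman, O.~Tamuz and P.~Vahidi Ferdowsi, \emph{Choquet-Deny groups and the infinite conjugacy class property}, Ann. of Math. 190 (2019).
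\bibitem{gmt} E.~Gorokhovsky, N.~Matte Bon and O.~Tamuz, \emph{A quantitative Neumann lemma for finitely generated groups}, arXiv:2203.11099.
\bibitem{ggmt} W.~T.~Gowers, B.~Green, F.~Manners and T.~Tao, \emph{On a conjecture of Marton}, Ann. of Math. 201 (2025).
\bibitem{grigorchuk} R.~Grigorchuk, \emph{On the reduction of GAP Conjecture to certain classes of groups and around}, arXiv:2611.16279.
\bibitem{gromov} M.~Gromov, \emph{Groups of polynomial growth and expanding maps}, Publ. Math. IH\'ES 53 (1981).
\bibitem{holevo} A.~S.~Holevo, \emph{Bounds for the quantity of information transmitted by a quantum communication channel}, Probl. Inf. Transm. 9 (1973).
\bibitem{kaimanovich} V.~A.~Kaimanovich, \emph{The Poisson formula for groups with hyperbolic properties}, Ann. of Math. 152 (2000).
\bibitem{kv} V.~A.~Kaimanovich and A.~M.~Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. 11 (1983).
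\bibitem{kw} J.~Kiefer and J.~Wolfowitz, \emph{The equivalence of two extremum problems}, Canad. J. Math. 12 (1960).
\bibitem{kleiner} B.~Kleiner, \emph{A new proof of Gromov's theorem on groups of polynomial growth}, J. Amer. Math. Soc. 23 (2010).
\bibitem{milnor} J.~Milnor, \emph{Growth of finitely generated solvable groups}, J. Differential Geom. 2 (1968).
\bibitem{nayak} A.~Nayak, \emph{Optimal lower bounds for quantum automata and random access codes}, Proc. 40th FOCS (1999).
\bibitem{neumann} B.~H.~Neumann, \emph{Groups covered by permutable subsets}, J. London Math. Soc. 29 (1954).
\bibitem{st} Y.~Shalom and T.~Tao, \emph{A finitary version of Gromov's polynomial growth theorem}, Geom. Funct. Anal. 20 (2010).
\bibitem{wolf} J.~A.~Wolf, \emph{Growth of finitely generated solvable groups and curvature of Riemannian manifolds}, J. Differential Geom. 2 (1968).
\end{thebibliography}

\end{document}
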